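\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corol}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\tri}{\hfill$\blacktriangle$}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\s}{{\mathbb S}}
\newcommand{\M}{{\mathbb M}}
\newcommand{\CP}{{\mathbb C}P}
\newcommand{\Hi}{{\mathcal H}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\rad}{{\mathfrak r}}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
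\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\UT}{UT}

\begin{document}

\title[Non-amenable unitary groups]{Non-amenable unitary groups and the
local structure of simple nuclear $C^\ast$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct a simple separable unital nuclear $C^\ast$-algebra $A$, with a
unique tracial state and satisfying the UCT, such that the group of connected
components of its unitary group $U(A)$ contains a free group of rank two. The
same is true of all matrix algebras over $A$. Thus $U(A)$ is not amenable in
the norm topology, although in every representation of $A$ its action on the
unit sphere has the concentration property. This disproves two conjectures of
Alekseev, Schmidt and Thom. We go on to show that the two free generators
cannot be simultaneously approximated in a subalgebra of finite nuclear
dimension. Consequently, a nuclear $C^\ast$-algebra need not have locally
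finite nuclear dimension, and a simple separable stably finite nuclear
$C^\ast$-algebra need not be approximately subhomogeneous. The main tool is a
homotopy invariant of unitaries which takes values in a group of infinite
triangular matrices, the entries being Euler numbers.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $A$ be a unital $C^\ast$-algebra, and give its unitary group $U(A)$ the
norm topology. Each representation of $A$ in a Hilbert space $\Hi$ makes $U(A)$
act on the unit sphere $\s_\Hi$. These are the most accessible actions of the
group, and one would like to know how much of its dynamics they determine.
Do they, in particular, decide whether it is amenable? Three notions are
involved here.

\begin{defin}
A topological group is {\it amenable} if each of its continuous actions on a
non-empty compact space preserves a probability measure. A unitary
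representation $\pi$ of a group $G$ in $\Hi$ is {\it amenable} (Bekka
\cite{B}) if some state on ${\mathcal L}(\Hi)$ is invariant under conjugation
by $\pi(G)$. The system $(\s_\Hi,G)$ has the {\it concentration property}
(Milman, see \cite{GrM,P}) if each finite cover of $\s_\Hi$ has a member $S$
such that, for every $\epsilon>0$, any finitely many translates of the
$\epsilon$-neighbourhood of $S$ have a common point. \tri
\end{defin}

Building on the work of Gromov and Milman \cite{GrM}, Pestov \cite{P} related
these notions as follows.

\begin{itemize}
\item If $(\s_\Hi,G)$ has the concentration property, then $\pi$ is amenable.
If $\dim\Hi=\infty$ and all subrepresentations of finite codimension are
amenable, then $(\s_\Hi,G)$ has the concentration property (\cite{P},
Corollary 3.3 and Theorem 6.4).
\item Amenability of a locally compact group is equivalent to the
concentration property of the spheres of all its infinite-dimensional strongly
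continuous unitary representations (\cite{P}, Theorem 7.4).
\end{itemize}

There is a natural candidate for such a criterion in the case of $U(A)$. If
this group is amenable, then $A$ is nuclear and all representations of $A$ are
amenable as representations of $U(A)$. For a nuclear algebra the latter
condition holds exactly when every non-zero quotient has a tracial state (see
\cite{AST}). Alekseev, Schmidt and Thom conjectured, as a part of Conjecture
1.1 in \cite{AST}, that nothing more is needed: {\it if $A$ is separable and
nuclear, and every non-zero quotient of $A$ has a tracial state, then $U(A)$
is amenable.} In the same paper they conjectured that {\it the discrete group
$\pi_0U(A)=U(A)/U_0(A)$ of connected components is amenable for every nuclear
$A$.} The evidence includes the following results.

\begin{itemize}
\item The algebra $A$ is nuclear if and only if $U(A)$ is amenable in the weak
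topology (Paterson \cite{Pat}).
\item The group $U(A)$ is amenable if $A$ is an inductive limit of
one-dimensional noncommutative CW-complexes \cite{AST}.
\item If $A$ is simple and nuclear and has a unique tracial state, then $U(A)$
is amenable in the topology of the trace $2$-norm and skew-amenable in the
weak topology (Ozawa \cite{Oz}).
\end{itemize}

Both conjectures are false, even in the setting of the last result. Here $F_2$
is the free group of rank two, and UCT stands for the universal coefficient
theorem of \cite{RS}.
\vskip .3cm

\noindent{\bf Theorem \ref{main}.} {\it There is a simple, separable, unital,
nuclear, quasidiagonal $C^\ast$-algebra $A$, satisfying the UCT and having a
unique tracial state, such that $\pi_0U(\M_\nu(A))$ contains $F_2$ for every
$\nu\geq1$. In particular, none of the groups $U(\M_\nu(A))$ is amenable in
the norm topology.} \qed
\vskip .3cm

The representations of the algebra show no sign of this.
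\vskip .3cm

\noindent{\bf Corollary \ref{spheres}.} {\it For every unital representation
of $A$ in a Hilbert space $\Hi\neq0$, the system $(\s_\Hi,U(A))$ has the
concentration property. However, $U(A)$ has a norm-continuous
infinite-dimensional unitary representation whose sphere does not have the
concentration property.} \qed
\vskip .3cm

The free group is also an obstruction to building $A$ from simpler pieces. A
$C^\ast$-algebra is {\it subhomogeneous} if the dimensions of its irreducible
representations are bounded, and {\it approximately subhomogeneous} (ASH) if
it is an inductive limit of such algebras. It is a long-standing question of
the classification programme whether all simple separable stably finite
nuclear $C^\ast$-algebras are ASH; see \cite{ENST} for background. A much
weaker property was introduced by Winter \cite{W}: an algebra has {\it locally
finite nuclear dimension} if each of its finite subsets lies arbitrarily close
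to a $C^\ast$-subalgebra of finite nuclear dimension \cite{WZ}, no common
bound on the dimensions being required. This is a hypothesis of the
${\mathcal Z}$-stability theorem of \cite{W}, which raises the question of
whether it follows from nuclearity. The answer to both questions is negative.
We know of no earlier counter-example to either.
\vskip .3cm

\noindent{\bf Theorem \ref{lfnd}.} {\it The algebra $A$ does not have locally
finite nuclear dimension. In particular, it is not approximately
subhomogeneous.} \qed
\vskip .3cm

The closest earlier result is due to Toms \cite{T}, who recently constructed
a simple unital $C^\ast$-algebra for which the map from $\pi_0U$ to $K_1$ is
not injective. His algebra is approximately homogeneous. For such algebras the
group of components is locally nilpotent (cf.\ Lemma \ref{nil}), so that we
need building blocks of a different kind.

Ours are algebras of band matrices over an infinite chain of sites, in which
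the coupling between two neighbours can be switched off continuously (Section
\ref{chains}). To a unitary and a finite interval $(m,n]$ of sites we attach
an integer, which counts the zeros of a section of a vector bundle. These
integers turn out to multiply as the entries of a triangular matrix (Section
\ref{matrices}). The mechanism is modelled on Chen's iterated integrals
\cite{C}, and freeness is then detected as in the Magnus embedding \cite{Ma}.
In Section \ref{simple} we pass to a simple algebra by Villadsen's method
\cite{V} of twisting point evaluations by line bundles. The dynamical
consequences are in Section \ref{dynamical}.

For Theorem \ref{lfnd} we show that the group of components of a
subhomogeneous algebra is solvable, with derived length bounded in terms of
the nuclear dimension alone (Section \ref{lemmas}). We then show that the free
group remains visible in subhomogeneous quotients of subalgebras with
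boundedly many generators (Section \ref{vis}). Working on the zero set of a
section with non-zero Euler class, as we do there, is a device familiar from
Villadsen-type constructions; compare \cite{T}.

\section{\label{chains}Algebras of chains}

For a $C^\ast$-algebra $C$, let $U(C)$ be the group of those unitaries of the
unitization which belong to $1+C$. For unital $C$ we identify it with the
usual unitary group. Its identity component $U_0(C)$ consists of the finite
products of elements $\exp(ib)$, $b=b^\ast\in C$, and
$\pi_0U(C)=U(C)/U_0(C)$. All vector bundles are complex, Hermitian and of
constant rank. The trivial bundle of rank $R$ is denoted by $\theta^R$, and a
bundle keeps its name when pulled back along a coordinate projection.

Let $V$ be a bundle of rank $r\geq1$ over a non-empty compact metrizable space
$X$. Write $\E(V)$ for the $C^\ast$-algebra of continuous sections of
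$\End V$.

\begin{defin}
A {\it configuration} is a sequence $\omega=(x_i,c_i)_{i\in\Z}$ in
$X\times[0,1]$ such that
\begin{equation}\label{disc}
c_{i-1}^2+c_i^2\leq1\quad\text{for every even } i.
\end{equation}
We think of $c_i$ as the coupling between the sites $i$ and $i+1$. An even
site $i$ is {\it vacant} if equality holds in (\ref{disc}). A finite interval
$J=(m,n]=\{m+1,\dots,n\}$ is {\it isolated} if $c_m=c_n=0$. The configurations
form a compact metrizable space $\Omega$, and we put
$\Hi_\omega=\bigoplus_{i\in\Z}V_{x_i}$. \tri
\end{defin}

Consider the families $a=(a(\omega))_{\omega\in\Omega}$ of matrices with
entries $a_{ij}(\omega)\colon V_{x_j}\to V_{x_i}$ which satisfy the following
conditions.
\begin{enumerate}
\item[(C1)] Each entry depends continuously on $\omega$, and
$a_{i+4,j+4}(\omega)=a_{ij}(\omega^+)$, where
$\omega^+=(x_{k+4},c_{k+4})_{k\in\Z}$.
\item[(C2)] If $c_k=0$, then $a_{ij}(\omega)=0$ and $a_{ji}(\omega)=0$
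whenever $i\leq k<j$.
\item[(C3)] If $J$ is isolated in both $\omega$ and $\omega'$, and the two
configurations agree on $J$, then $a_{ij}(\omega)=a_{ij}(\omega')$ for
$i,j\in J$.
\item[(C4)] If $i$ is vacant in $\omega$, then the $i$-th row and the $i$-th
column of $a(\omega)$ vanish.
\item[(C5)] The entry $a_{ij}$ vanishes identically once $\abs{i-j}$ is large
enough.
\end{enumerate}
By (C1), (C5) and compactness, such a family is a bounded family of operators
on the spaces $\Hi_\omega$. These families form a $\ast$-algebra, whose closure
in the norm $\sup_\omega\norm{a(\omega)}$ we denote by $I(V)$. All elements of
$I(V)$ satisfy (C1)--(C4).

For $b\in\E(V)$ put $\Delta(b)(\omega)=\bigoplus_ib(x_i)$. This family
satisfies all the conditions except possibly (C4), and it multiplies $I(V)$
into itself. Therefore
\[A(V)=I(V)+\Delta(\E(V))\]
is a unital $C^\ast$-algebra containing $I(V)$ as an ideal. Every point of $X$
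occurs at a vacant site of some configuration, so the sum is direct. We obtain
a $\ast$-homomorphism $q\colon A(V)\to\E(V)$ with kernel $I(V)$ and
$q\circ\Delta=\mathrm{id}$. It gives a continuous retraction
\begin{equation}\label{retr}
U(A(V))\to U(I(V)),\qquad a\mapsto\hat a=a\,\Delta(q(a))^{-1}.
\end{equation}

For $J=(m,n]$ let $\Omega_J$ be the compact space of all finite sequences
$(x_i)_{i\in J}$, $(c_i)_{m<i<n}$ satisfying (\ref{disc}) for even $i\in J$,
with the convention $c_m=c_n=0$. It carries the bundle $V_J$ with fibres
$\bigoplus_{i\in J}V_{x_i}$. Extend $\omega\in\Omega_J$ to a configuration by
putting $c_i=0$ and $x_i=x_\ast$ for the remaining indices, where $x_\ast\in X$
is fixed, and let $a_J(\omega)$ be the block $(a_{ij})_{i,j\in J}$ of
$a\in A(V)$ at this configuration. Then $a_J$ is a continuous section of
$\End V_J$, and $a\mapsto a_J$ is a unital $\ast$-homomorphism by (C2). By
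(C3), the same block appears at every extension of $\omega$ in which $J$ is
isolated.

\begin{prop}\label{block}
The algebra $A(V)$ is separable and nuclear, and it belongs to the bootstrap
class of \cite{RS}. Its finite-dimensional representations separate points.
\end{prop}

\begin{proof}
A family of given band width is determined, through (C1), by finitely many
continuous sections of bundles over $\Omega$. This gives separability.

If $a\neq0$, then some entry $a_{ij}$ is non-zero on a non-empty open subset
of $\Omega$. This subset contains a configuration with $c_k=0$ for all large
$\abs k$. Hence $a_J(\omega)\neq0$ for some $J$ and some $\omega\in\Omega_J$.

The formula $\alpha_\lambda(a)_{ij}=\lambda^{i-j}a_{ij}$ defines a continuous
action of the circle $\T$ on $A(V)$. The crossed product $A(V)\rtimes\T$ is
isomorphic to the fixed point algebra of $A(V)\otimes{\mathcal K}(l_2(\Z))$
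under the diagonal action, where $\lambda$ multiplies the $k$-th basis vector
$\delta_k$ of $l_2(\Z)$ by $\lambda^k$. It is therefore the closure of the
increasing union of the algebras
\[\bigl(A(V)\otimes{\mathcal K}(l_2\{-p,\dots,p\})\bigr)^{\T},
\qquad p\geq1.\]
The $p$-th of them acts faithfully on the family of spaces
$\Hi_\omega\otimes l_2\{-p,\dots,p\}$ and preserves their decompositions into
the subspaces $\bigoplus_{i+k=l}V_{x_i}\otimes\delta_k$, $l\in\Z$. These have
dimension $(2p+1)r$, so the algebra is subhomogeneous. The bootstrap class
consists of nuclear algebras, contains the separable algebras of type I, and
is closed under countable inductive limits, crossed products by $\Z$ and
stable isomorphism. It thus contains $A(V)\rtimes\T$. By Takai duality,
$(A(V)\rtimes\T)\rtimes\Z\cong A(V)\otimes{\mathcal K}$, and so it contains
$A(V)$.
\end{proof}

\begin{remark}\label{functor}
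Two formal properties of the construction will be used. Firstly,
$\M_\nu(A(V))=A(V^{\oplus\nu})$. Secondly, let $f\colon X'\to X$ be continuous
and let $V'$ be a bundle over $X'$, possibly zero. Applying $f$ at each site
maps configurations over $X'$ to configurations over $X$. By pulling matrix
entries back and extending them by zero on $V'$, we get a $\ast$-homomorphism
$A(V)\to A(f^\ast V\oplus V')$. It is injective if $f$ is onto. It takes
$I(V)$ into $I(f^\ast V\oplus V')$, and so induces a continuous homomorphism
$U(I(V))\to U(I(f^\ast V\oplus V'))$. \tri
\end{remark}

\section{\label{matrices}From unitaries to triangular matrices}

Let $O$ be an oriented manifold of dimension $2p$ without boundary, and let
$F$ be a continuous section of a bundle of rank $p$ over $O$ whose zero set
$Z$ is compact. The {\it Euler number} $\eu(F)\in\Z$ is the value of the
pull-back of the Thom class, an element of $H^{2p}(O,O\setminus Z)$, on the
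fundamental class in $H_{2p}(O,O\setminus Z)$. It has the following standard
properties.
\begin{enumerate}
\item[(E1)] It is additive over finitely many disjoint open sets covering $Z$.
In particular, it vanishes if $Z=\emptyset$.
\item[(E2)] It is invariant under homotopies whose zeros stay in a compact
set, and under complex bundle isomorphisms covering orientation-preserving
homeomorphisms.
\item[(E3)] It is multiplicative under Cartesian products. For closed $O$ it
is the top Chern number of the bundle.
\item[(E4)] It vanishes if $O=O'\times\s^k$, $k\geq1$, and both the bundle and
the section are pulled back from $O'$. (Indeed,
$H_{2p}(O',O'\setminus Z')=0$ for compact $Z'$, since $\dim O'<2p$.)
\end{enumerate}

Until the end of the proof of Proposition \ref{hom}, assume that {\it $X$ is a
closed oriented manifold of dimension $2r-1$, where $r=\rank V$, and that a
continuous section $e$ of $V$ of norm one is given.} Write
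$e_J=(e(x_i))_{i\in J}$ for the corresponding section of $V_J$.

We give each site of $J=(m,n]$ a time of its own, and allow two neighbours to
have different times only when they are decoupled. For $\alpha<\beta$ let
$Q_J[\alpha,\beta]$ be the compact set of all
$(\omega,t)\in\Omega_J\times\R^J$ such that
\[\alpha\leq t_{m+1}\leq\dots\leq t_n\leq\beta,\qquad
c_i(t_{i+1}-t_i)=0\quad(m<i<n).\]
Let $O_J[\alpha,\beta]$ be the subset on which $\alpha<t_i<\beta$ for all $i$
and no site is vacant.

This subset is a manifold. To see it, put
\begin{equation}\label{coord}
y_i=t_i-\sum_{m<l<i}c_l,\qquad i\in J.
\end{equation}
Then $t_{i+1}-t_i$ and $c_i$ are the positive and the negative part of
$y_{i+1}-y_i$. Hence (\ref{coord}) is a homeomorphism onto $\R^J$ from the set
of all $(c,t)$ with $c_i\geq0$, $t_i\leq t_{i+1}$ and $c_i(t_{i+1}-t_i)=0$.
The remaining conditions defining $O_J[\alpha,\beta]$ are strict inequalities.
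(The bounds $c_i\leq1$ follow from (\ref{disc}), since one of $i,i+1$ is
even.) Thus the coordinates $(y_i,x_i)_{i\in J}$ identify $O_J[\alpha,\beta]$
with an open subset of $(\R\times X)^J$. We give it the product orientation.
Its dimension is $2r\abs J=2\rank V_J$.

Call a continuous path $\gamma\colon[\alpha,\beta]\to1+I(V)$ {\it admissible}
if its two endpoints are unitary. Such a path defines a continuous section
$F_{\gamma,J}$ of $V_J$ over $Q_J[\alpha,\beta]$, whose $i$-th component is
\begin{equation}\label{section}
F_{\gamma,J}(\omega,t)_i=\bigl(\gamma(t_i)_J(\omega)\,e_J\bigr)_i\in V_{x_i}.
\end{equation}
The level sets of $i\mapsto t_i$ are intervals, and each of them is isolated
in $\omega$. If $K$ is such a level set, with common time $\tau$, then by (C2)
and (C3)
\begin{equation}\label{level}
\bigl(F_{\gamma,J}(\omega,t)_i\bigr)_{i\in K}
=\gamma(\tau)_K(\omega\vert_K)\,e_K.
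\end{equation}

\begin{lemma}\label{nozero}
If $F_{\gamma,J}(\omega,t)=0$, then no site of $J$ is vacant and none of the
elements $\gamma(t_i)$ is invertible. In particular, the zero set of
$F_{\gamma,J}$ is a compact subset of $O_J[\alpha,\beta]$.
\end{lemma}

\begin{proof}
If $i$ is vacant, then (\ref{section}) equals $e(x_i)\neq0$, by (C4) applied
to $\gamma(t_i)-1$. If $\gamma(\tau)$ is invertible, then so is its block in
(\ref{level}), and the right hand side of (\ref{level}) is non-zero.
\end{proof}

Let $\UT$ be the group of all upper triangular integer matrices indexed by
$\Z\times\Z$ with ones on the diagonal. (Each entry of a product is a finite
sum.) Define $\Phi(\gamma)\in\UT$ by
\[\Phi(\gamma)_{mn}=\eu\bigl(F_{\gamma,(m,n]}\bigr),\qquad m<n,\]
the Euler number being taken over $O_{(m,n]}[\alpha,\beta]$. An increasing
affine change of the time variable induces a homeomorphism of
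$(\R\times X)^J$ isotopic to the identity, so it does not affect
$\Phi(\gamma)$.

\begin{lemma}\label{paths}
Let $\gamma$ and $\gamma'$ be admissible paths.
\begin{enumerate}
\item The matrix $\Phi(\gamma)$ depends only on the endpoints of $\gamma$. It
is the identity if $\gamma$ consists of unitaries.
\item $\Phi(g\gamma)=\Phi(\gamma)$ for every $g\in U(I(V))$.
\item If $\gamma'$ begins where $\gamma$ ends, then the concatenation
satisfies $\Phi(\gamma\ast\gamma')=\Phi(\gamma)\Phi(\gamma')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The set $1+I(V)$ is convex, so two paths on $[\alpha,\beta]$ with the same
endpoints are joined by a linear homotopy of admissible paths. The zeros of
the resulting homotopy of sections form a closed subset of
$Q_J[\alpha,\beta]\times[0,1]$, contained in $O_J[\alpha,\beta]\times[0,1]$ by
Lemma \ref{nozero}. Now (E2) applies. For a path of unitaries there are no
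zeros at all.

(2) The operator $g_J(\omega)$ is block diagonal with respect to the level
sets of $t$. So (\ref{level}) gives
$F_{g\gamma,J}(\omega,t)=g_J(\omega)F_{\gamma,J}(\omega,t)$, and (E2) applies
again.

(3) Let $\gamma$ be defined on $[0,1]$ and $\gamma'$ on $[1,2]$, and let
$J=(m,n]$. Since $\gamma(1)$ is unitary, no $t_i$ equals $1$ at a zero of
$F=F_{\gamma\ast\gamma',J}$. The zeros are therefore covered by the disjoint
open sets
\[O^k=\{(\omega,t)\in O_J[0,2]\colon t_i<1\text{ for }i\leq k,\
t_i>1\text{ for }i>k\},\qquad m\leq k\leq n.\]
The sets $O^m=O_J[1,2]$ and $O^n=O_J[0,1]$ contribute $\Phi(\gamma')_{mn}$ and
$\Phi(\gamma)_{mn}$. If $m<k<n$, then $c_k=0$ on $O^k$, and consequently
\[O^k=O_{(m,k]}[0,1]\times O_{(k,n]}[1,2].\]
By (\ref{level}), the restriction of $F$ to this set is
$F_{\gamma,(m,k]}\times F_{\gamma',(k,n]}$. The coordinates (\ref{coord}) of
the two factors are obtained from those of $O^k$ by adding to every $y_i$ with
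$i>k$ the quantity $\sum_{m<l<k}c_l$, which is a continuous function of
$y_{m+1},\dots,y_k$. Such a shear is isotopic to the identity, so the
orientations agree. By (E1) and (E3),
\[\Phi(\gamma\ast\gamma')_{mn}
=\sum_{k=m}^n\Phi(\gamma)_{mk}\Phi(\gamma')_{kn}.\qedhere\]
\end{proof}

For $a\in U(I(V))$ put $\Phi(a)=\Phi(\gamma)$, where $\gamma$ is any
admissible path from $1$ to $a$, for instance $\gamma(\tau)=1-\tau+\tau a$.

\begin{prop}\label{hom}
The map $\Phi\colon U(I(V))\to\UT$ is a group homomorphism which is constant
on connected components.
\end{prop}

\begin{proof}
If $\gamma$ leads from $1$ to $a$ and $\gamma'$ from $1$ to $b$, then
$\gamma\ast(a\gamma')$ leads from $1$ to $ab$. Lemma \ref{paths} gives
$\Phi(ab)=\Phi(a)\Phi(b)$, and it shows that $\Phi$ is trivial on $U_0(I(V))$.
\end{proof}

Next we produce unitaries on which $\Phi$ can be computed. Let $X$ again be
an arbitrary compact metrizable space. Suppose that $V=\theta^R\oplus W$, where
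$R\geq1$, and that $z\colon X\to U(R)$ is continuous. Given a configuration
$\omega$, let $\iota_i\colon\C^R\to\Hi_\omega$ be the inclusion of the trivial
summand of $V_{x_i}$, and define isometries $\xi_i\colon\C^R\to\Hi_\omega$ by
\[\xi_i=\begin{cases}
\iota_i,& i\text{ odd},\\
c_{i-1}\iota_{i-1}+(1-c_{i-1}^2-c_i^2)^{1/2}\iota_i+c_i\iota_{i+1},
& i\text{ even}.\end{cases}\]
Within one residue class modulo $4$, the $\xi_i$ have orthogonal ranges. Hence
the operators
\begin{equation}\label{gens}
g_l(\omega)=1+\sum_{i\equiv l\ (\mathrm{mod}\ 4)}
\xi_i\bigl(z(x_i)-1\bigr)\xi_i^\ast,\qquad l=0,1,2,3,
\end{equation}
are unitary. Moreover, $g_l-1\in I(V)$. Conditions (C1) and (C5) are clear. If
$c_k=0$, then each $\xi_i$ is supported on the same side of the cut between
$k$ and $k+1$ as the site $i$. This gives (C2), and also (C3), since the block
over an isolated interval $J$ involves only the terms with $i\in J$. Finally,
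an even site $i$ meets the support of no $\xi_j$ with $j\neq i$, and when $i$
is vacant it does not meet that of $\xi_i$ either. This gives (C4). We call
\[u=g_0g_2,\qquad v=g_1g_3\]
the {\it standard pair} of $(V,z)$. The homomorphism of unitary groups in
Remark \ref{functor} takes it to the standard pair of
$(f^\ast V\oplus V',z\circ f)$.

Let $e$ be the first basis vector of $\C^R$. For each $R$ fix a continuous map
$\zeta_R\colon\s^{2R-1}\to U(R)$ such that the self-map $s\mapsto\zeta_R(s)e$
of the sphere has non-zero degree. For $R=1$ take the identity. For $R>1$ such
a map exists by the homotopy sequence of the fibration
$U(R-1)\to U(R)\to\s^{2R-1}$, because the even homotopy groups of a unitary
group are finite.

\begin{defin}\label{test}
A {\it test} for $(V,z)$ consists of a closed oriented manifold $Y$ of
dimension $2p\geq0$, a continuous map $f\colon\s^{2R-1}\times Y\to X$ and a
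bundle $V'$ over $Y$, such that
\begin{itemize}
\item $z(f(s,y))=\zeta_R(s)$ for all $s$ and $y$;
\item $f^\ast W$ is the pull-back of a bundle $W_Y$ over $Y$;
\item the bundle $W_Y\oplus V'$ has rank $p$ and a non-zero top Chern number.
\end{itemize}
Proposition \ref{hom} applies to the bundle $f^\ast V\oplus V'$, of rank
$R+p$, with the constant section $e$ of $\theta^R$. The composition
$U(I(V))\to U(I(f^\ast V\oplus V'))\to\UT$ will be called the {\it invariant
of the test,} and again denoted by $\Phi$. \tri
\end{defin}

Every $w\neq1$ in $F_2$ is uniquely a product of non-zero powers of the two
generators, taken alternately. The number of these powers is the {\it syllable
length} of $w$.

\begin{prop}\label{free}
Let $u,v$ be the standard pair of $(V,z)$, and let $\Phi$ be the invariant of
a test. If $w\neq1$ has syllable length $\ell$, then
$\Phi(w(u,v))_{m,m+\ell}\neq0$ for some $m$. In particular,
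$w(u,v)\notin U_0(A(V))$.
\end{prop}

\begin{proof}
We compute $\Phi(g_l)$ from the straight path. Suppose that $J$ contains a
site $j\not\equiv l\pmod 4$. By (\ref{gens}), the section (\ref{section}) does
not depend on the coordinate in $\s^{2R-1}$ at the site $j$, and neither does
the bundle. So the Euler number is zero by (E4). The only other possibility is
$J=\{i\}$ with $i\equiv l\pmod 4$. Here $\xi_i=\iota_i$, and the section is
\[(t,s,y)\mapsto\bigl((1-t)e+t\zeta_R(s)e\bigr)\oplus0
\quad\text{on }(0,1)\times\s^{2R-1}\times Y.\]
The Euler number of the first summand, over $(0,1)\times\s^{2R-1}$, is up to
sign the difference of the degrees at $t=1$ and $t=0$, which is non-zero. By
(E3), the whole section has Euler number $\chi\neq0$, the same for all $i$.

Let $\varepsilon_{mn}$ be the matrix units. We have shown that
$\Phi(g_l)=1+\chi\sum_{i\equiv l}\varepsilon_{i-1,i}$. Let $S_0$ and $S_1$ be
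the sums of the $\varepsilon_{i-1,i}$ over even and over odd $i$ respectively.
As $\varepsilon_{i-1,i}\varepsilon_{j-1,j}=0$ for $i,j$ of the same parity,
\[\Phi(u^k)=1+k\chi S_0,\qquad\Phi(v^k)=1+k\chi S_1\qquad(k\in\Z).\]
Let $k_1,\dots,k_\ell$ be the exponents of the syllables of $w$. Choose $m+1$
even if $w(u,v)$ begins with a power of $u$, and odd otherwise. When
$\Phi(w(u,v))$ is expanded, only the term containing $\ell$ factors $S_0,S_1$
contributes to the entry $(m,m+\ell)$. This entry therefore equals
$k_1\cdots k_\ell\chi^\ell\neq0$.

Thus $w(u,v)\notin U_0(I(V))$. The retraction (\ref{retr}) shows that
$w(u,v)\notin U_0(A(V))$.
\end{proof}

\begin{example}
Take $X=\T$, $V=\theta^1$ and $z$ the identity map. There is a test with $Y$ a
point. Hence $A(\theta^1)$ is already a separable nuclear $C^\ast$-algebra
whose group of components contains $F_2$. \tri
\end{example}

The auxiliary bundle $V'$ will be non-zero only in Section \ref{vis}, where we
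use the following vanishing criterion.

\begin{lemma}\label{vanish}
Let $\Phi$ be the invariant of a test $(Y,f,V')$, let $a\in U(I(V))$, and let
$J=(m,n]$. Form the space $\Omega_J$ over $\s^{2R-1}\times Y$. Suppose that the
bundle $V'_J$ has a continuous section $\eta$ over $\Omega_J$ such that
$a_J(f\omega)e_J=e_J$ whenever $\eta(\omega)=0$. Then $\Phi(a)_{mn}=0$.
\end{lemma}

\begin{proof}
For the straight path, the section which defines $\Phi(a)_{mn}$ has the form
$F\oplus0$ in $(f^\ast V)_J\oplus V'_J$. The zeros of the sections
$F\oplus\lambda\eta$, $0\leq\lambda\leq1$, lie in the compact zero set of $F$.
Wherever $\eta$ vanishes we have $F=e_J\neq0$, so $F\oplus\eta$ has no zeros.
Apply (E2) and (E1).
\end{proof}

\section{\label{simple}From chains to a simple algebra}

We define by recursion spaces $X_k$, bundles $V_k$ over them, and unital
embeddings of each algebra $A_k=A(V_k)$ into the next. Begin with
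\[X_1=\prod_{R=1}^\infty\s^{2R-1},\qquad V_1=\theta^1.\]
Suppose that $A_1\subseteq\dots\subseteq A_k$ have been defined, and that a
dense sequence has been fixed in each of them. By Proposition \ref{block} and
by taking direct sums, we can choose a unital representation
$\sigma_k\colon A_k\to\M_{D_k}$ such that
\begin{equation}\label{sigma}
D_k\geq k\rank V_k,\qquad\norm{\sigma_k(a)}\geq\norm a-1/k,
\end{equation}
the second inequality holding for the first $k$ terms $a$ of each of the $k$
sequences. Choose an integer $M_k\geq1$, with $M_k\geq M_{k-1}$ if $k>1$, such
that some $M_k$ continuous sections of $V_k$ span every fibre. Put
\[\mu_k=kM_k,\qquad X_{k+1}=X_k\times\CP^{\mu_kD_k},\qquad
V_{k+1}=V_k\oplus(L_k\otimes\C^{D_k}),\]
where $L_k$ is the hyperplane line bundle over the new projective space.
Remark \ref{functor} provides a non-unital embedding
$\psi_k\colon A_k\to A_{k+1}$. We embed $A_k$ unitally in $A_{k+1}$ by
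\begin{equation}\label{connect}
a\mapsto\psi_k(a)+\Delta\bigl(0\oplus(1_{L_k}\otimes\sigma_k(a))\bigr).
\end{equation}
The two summands lie under the orthogonal projections $\psi_k(1)$ and
$P_k=1-\psi_k(1)$.

{\it From now on, $A$ is the inductive limit of this sequence,} and the $A_k$
are regarded as its subalgebras. We shall use the standard fact that two
unitaries of $\M_\nu(A_k)$ which are homotopic in $U(\M_\nu(A))$ are homotopic
in $U(\M_\nu(A_K))$ for all sufficiently large $K$.

\begin{lemma}\label{properties}
The algebra $A$ is simple, separable, nuclear and quasidiagonal, satisfies the
UCT, and has a unique tracial state. Every non-zero unital representation of
$A$ is amenable as a representation of $U(A)$.
\end{lemma}

\begin{proof}
Separability, nuclearity and the UCT follow from Proposition \ref{block}. By
(\ref{sigma}), $\norm{\sigma_k(a)}\to\norm a$ for every $a\in\bigcup_jA_j$.

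A non-zero closed ideal of $A$ contains a non-zero element $a$ of some $A_j$.
Take $k\geq j$ with $\sigma_k(a)\neq0$. By (\ref{connect}), $P_ka=\Delta(b)$
for a nowhere vanishing section $b\in\E(V_{k+1})$. Such a section generates
$\E(V_{k+1})$ as an ideal, so the given ideal contains $1$. Thus $A$ is
simple.

Let $A$ act unitally on $\Hi\neq0$. The action is faithful, and by Arveson's
theorem $\sigma_k$ extends to a unital completely positive map
$\tilde\sigma_k\colon{\mathcal L}(\Hi)\to\M_{D_k}$. On $A$ these maps are
asymptotically multiplicative and asymptotically isometric, so $A$ is
quasidiagonal. The multiplicative domain of $\tilde\sigma_k$ contains $A_k$.
Hence the state $\phi_k=\tr\circ\,\tilde\sigma_k$, where $\tr$ is the
normalized trace, satisfies $\phi_k(aT)=\phi_k(Ta)$ for $a\in A_k$ and
$T\in{\mathcal L}(\Hi)$. Any weak$^\ast$ cluster point of $(\phi_k)$ is
invariant under conjugation by $U(A)$. So the representation is amenable, and
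$A$ has a tracial state.

Let $\tau$ be any tracial state on $A$. Tracial states on $\E(V_{k+1})$ are
integrals of the normalized traces of the fibres, so
$\tau(P_k)=D_k/(D_k+\rank V_k)\geq k/(k+1)$. For $a\in A_k$, formula
(\ref{connect}) gives $\tau(a)=\tau(\psi_k(a))+\tau(P_k)\tr\sigma_k(a)$,
whence
\[\abs{\tau(a)-\tr\sigma_k(a)}\leq2\norm a/(k+1).\]
This determines $\tau$ on $\bigcup_jA_j$.
\end{proof}

\begin{thm}\label{main}
There is a simple, separable, unital, nuclear, quasidiagonal $C^\ast$-algebra
$A$, satisfying the UCT and having a unique tracial state, such that
$\pi_0U(\M_\nu(A))$ contains $F_2$ for every $\nu\geq1$. In particular, none
of the groups $U(\M_\nu(A))$ is amenable in the norm topology.
\end{thm}

\begin{proof}
We use the algebra of Lemma \ref{properties}. Fix $\nu$, and put
$\rho_j=\min\{\mu_j,\nu\}D_j$. Over $\CP^{\mu_jD_j}$ there is a decomposition
\[L_j^{\oplus\nu D_j}\cong\theta^{\nu D_j-\rho_j}\oplus W_j,
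\qquad\rank W_j=\rho_j.\]
There is nothing to prove if $\mu_j\geq\nu$. Otherwise one uses repeatedly
that a bundle whose real rank exceeds the dimension of the base manifold has a
nowhere vanishing section. The total Chern class of $W_j$ is
$(1+c_1(L_j))^{\nu D_j}$. So the restriction of $W_j$ to a linear subspace
$\CP^{\rho_j}$ has top Chern number $\binom{\nu D_j}{\rho_j}\neq0$.

Since $\mu_j\geq j$, no trivial summand occurs for $j\geq\nu$. Put
$R=\nu+\sum_{j<\nu}(\nu D_j-\rho_j)$. For every $K\geq\nu$ we then have
\[V_K^{\oplus\nu}=\theta^R\oplus\bigoplus_{j<K}W_j.\]
Let $z\colon X_K\to U(R)$ be the projection onto the factor $\s^{2R-1}$
followed by $\zeta_R$, and let $u_K,v_K\in\M_\nu(A_K)$ be the standard pair of
$(V_K^{\oplus\nu},z)$. The unitary group of $\M_{\nu D_K}$ is connected. So by
(\ref{connect}), the image of $u_K$ in $\M_\nu(A_{K+1})$ is homotopic to
$\psi_K(u_K)+P_K\otimes1_\nu=u_{K+1}$, where $\psi_K$ is applied entrywise. The
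same holds for $v_K$.

For every $K\geq\nu$ there is a test for $(V_K^{\oplus\nu},z)$. Take
$Y=\prod_{j<K}\CP^{\rho_j}$ and $V'=0$, and let $f$ be the inclusion obtained
by fixing a point in each of the spheres other than $\s^{2R-1}$. By
Proposition \ref{free}, $w(u_K,v_K)\notin U_0(\M_\nu(A_K))$ for all $w\neq1$
and all $K\geq\nu$. It follows that $w(u_\nu,v_\nu)\notin U_0(\M_\nu(A))$.
Thus the classes of $u_\nu$ and $v_\nu$ generate a free group of rank two.

Finally, $\pi_0U(\M_\nu(A))$ is a discrete quotient of $U(\M_\nu(A))$ and is
not amenable, whereas amenability passes to quotients.
\end{proof}

\begin{remark}
As $K_1(A)$ is abelian, the kernel of $\pi_0U(\M_\nu(A))\to K_1(A)$ contains
the commutator subgroup of $F_2$, a free group of infinite rank. \tri
\end{remark}

\section{\label{dynamical}Consequences for the dynamics of spheres}

\begin{corol}\label{spheres}
For every unital representation of $A$ in a Hilbert space $\Hi\neq0$, the
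system $(\s_\Hi,U(A))$ has the concentration property. However, $U(A)$ has a
norm-continuous infinite-dimensional unitary representation whose sphere does
not have the concentration property.
\end{corol}

\begin{proof}
The algebra $A$ is simple and infinite-dimensional, so $\dim\Hi=\infty$. It is
spanned by its unitaries, so every non-zero subrepresentation of $U(A)$ in
$\Hi$ comes from a representation of $A$, and is amenable by Lemma
\ref{properties}. Theorem 6.4 of \cite{P}, quoted in the Introduction, gives
the first claim.

For the second, let $U(A)$ act on $l_2(\pi_0U(A))$ by left translations. The
kernel is open, so the representation is norm-continuous. An invariant state
would restrict to an invariant mean on the multiplication operators
$l_\infty(\pi_0U(A))$, which is impossible by Theorem \ref{main}. So the
representation is not amenable, and Corollary 3.3 of \cite{P} applies.
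\end{proof}

\begin{remark}
In the language of flows (\cite{P}, Propositions 2.1 and 3.1), the Samuel
compactification of each sphere of the first kind contains a $U(A)$-fixed
point, while that of the second does not even carry an invariant probability
measure. Notice also that $U(A)$ is both amenable and skew-amenable in the
weak topology \cite{Pat,Oz}. These two properties together therefore do not
imply amenability in the norm topology. \tri
\end{remark}

\section{\label{lemmas}Some lemmas on subhomogeneous algebras}

Recall from \cite{WZ} that a $C^\ast$-algebra $C$ has {\it nuclear dimension}
at most $d$ if its identity map is a point-norm limit of maps
$\sum_{j=0}^d\varphi_j\circ\varphi_j'$, where $\varphi_j'\colon C\to E_j$ and
$\varphi_j\colon E_j\to C$ are completely positive contractions, the algebras
$E_j$ are finite-dimensional, and each $\varphi_j$ has order zero. The last
condition means that $\varphi_j(b)$ is the image of
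$\mathrm{id}_{(0,1]}\otimes b$ under a $\ast$-homomorphism
$C_0(0,1]\otimes E_j\to C$. Nuclear dimension does not increase on passing to
ideals, quotients and unitizations, and for a separable continuous trace
algebra it is the covering dimension of the spectrum (\cite{WZ}, Section 2).

An algebra is {\it $n$-homogeneous} if all its irreducible representations
have dimension $n$. It is then the algebra of sections vanishing at infinity
of a locally trivial bundle with fibre $\M_n$ over its spectrum. For any $C$,
let $\rad_n(C)$ be the intersection of the kernels of all representations of
dimension at most $n$, so that $\rad_0(C)=C$. The algebra
$\rad_{n-1}(C)/\rad_n(C)$ is $n$-homogeneous or zero. By the Amitsur--Levitzki
theorem, $\rad_n(C)$ is the closed ideal generated by the values on $C$ of the
standard polynomial in $2n$ variables. For these facts see \cite{Bl}, IV.1.

For each closed ideal $C'$ of $C$ the sequence
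\begin{equation}\label{exact}
\pi_0U(C')\to\pi_0U(C)\to\pi_0U(C/C')
\end{equation}
is exact, because products of exponentials can be lifted. The next two lemmas
use classical arguments: that of G.~W. Whitehead \cite{Wh}, and the stable
range argument of non-stable $K$-theory, cf.\ \cite{Th}.

\begin{lemma}\label{nil}
Let $C$ be separable and $n$-homogeneous, with spectrum of dimension at most
$d$. Then $\pi_0U(C)$ is nilpotent of class at most $d+1$.
\end{lemma}

\begin{proof}
Let $a_0,\dots,a_{d+1}\in U(C)$. After a small perturbation by functional
calculus, $a_{d+1}=1$ outside a compact subset $K$ of the spectrum. Near each
point of $K$, every $a_j$ has a continuous logarithm. Since $\dim K\leq d$, we
can write $K=K_0\cup\dots\cup K_d$, where each $K_j$ is a finite disjoint
union of closed sets on which these logarithms exist. For $j\leq d$ we thus
have $a_j=\exp(ib_j)$ on $K_j$, and $b_j$ extends to a self-adjoint element of
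$C$. Replace $a_j$ by the homotopic unitary $a_j\exp(-ib_j)$. At every point
of the spectrum one of $a_0,\dots,a_{d+1}$ now equals $1$, and so
$[a_0,[a_1,\dots[a_d,a_{d+1}]\dots]]=1$.
\end{proof}

Let $T$ be the algebra of continuous maps $h\colon[0,1]\to\M_2$ such that
$h(0)=0$ and $h(1)\in\C\oplus0$.

\begin{lemma}\label{cone}
Let $C$ be separable and $n$-homogeneous, with spectrum of dimension at most
$d$, where $d<n$. Then $U(T\otimes C)$ is connected.
\end{lemma}

\begin{proof}
The group $\Lambda=U(T\otimes\M_n)$ consists of the paths in $U(2n)$ from $1$
to a point of $U(n)\oplus1$. It is the homotopy fibre of the inclusion
$U(n)\to U(2n)$. As $U(2n)/U(n)$ is $2n$-connected, $\Lambda$ is
$(2n-1)$-connected, and in particular $d$-connected. It is also separable,
metrizable and locally contractible. By Kuratowski's extension theorem
(\cite{K}, \S53), every continuous map into $\Lambda$ from a closed subset of
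a compact metrizable space of dimension at most $d+1$ extends to the whole
space.

Let $P$ be the spectrum of $C$. An element $a\in U(T\otimes C)$ is a section,
tending to $1$ at infinity, of a locally trivial bundle of groups over $P$
with fibre $\Lambda$. As before, we may assume that $a=1$ outside a compact
set $K$. Cover $K$ by finitely many compact sets $K_j$ over which the bundle
is trivial. Define a section over a closed subset of $P\times[0,1]$ to be $a$
on $P\times\{0\}$, and $1$ on $P\times\{1\}$ and on
$\overline{P\setminus K}\times[0,1]$. Extend it successively over the sets
$K_j\times[0,1]$. The resulting section is continuous and equals $1$ outside a
compact set. It is therefore a norm-continuous path from $a$ to $1$.
\end{proof}

It is essential that the following bound does not involve the dimensions of
the irreducible representations.

\begin{lemma}\label{solv}
If $C$ is separable and subhomogeneous, of nuclear dimension at most $d$, then
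$\pi_0U(C)$ is solvable of derived length at most $d^2+d+1$.
\end{lemma}

\begin{proof}
The algebras $C_n=\rad_{n-1}(C)/\rad_n(C)$ have spectra of dimension at most
$d$. The ideal $C'=\rad_d(C)$ has a finite composition series with factors
$C_n$, $n>d$. Tensoring with $T$ preserves exact sequences, so
$U(T\otimes C')$ is connected by Lemma \ref{cone} and (\ref{exact}).

Let $a,b\in U(C')$, and let $(o_t)$ be a path in $U(2)$ from the flip $o_0$ of
the two coordinates to $o_1=1$. The path of group commutators
\[t\mapsto[\,a\oplus1,\ o_t(b\oplus1)o_t^\ast\,]\]
starts at $1$, ends at $[a,b]\oplus1$, and is an element of $U(T\otimes C')$.
This element is homotopic to $1$. Evaluating the homotopy at $t=1$, we get
$[a,b]\in U_0(C')$. Thus $\pi_0U(C')$ is abelian.

By Lemma \ref{nil}, each of the $d$ groups $\pi_0U(C_n)$, $1\leq n\leq d$, has
derived length at most $d+1$. Repeated use of (\ref{exact}) completes the
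proof.
\end{proof}

\section{\label{vis}Nuclearity {\it vis-\`a-vis} nuclear dimension}

We return to the simple algebra $A$, with $\nu=1$ in the proof of Theorem
\ref{main}. Thus $R=1$, the map $z$ is the projection onto the circle factor,
and $u_K,v_K$ is the standard pair of $(V_K,z)$. Write $u=u_1$ and $v=v_1$.

Although $A$ has no finite-dimensional representations, the next lemma says
that subalgebras with few generators have enough of them to detect a given
word in $u$ and $v$. This is the purpose of the large multiplicities $\mu_k$.

\begin{lemma}\label{few}
For every $w\neq1$ in $F_2$ and every $N\geq1$ there is an integer $\kappa$
with the following property. If a $C^\ast$-algebra $C$ is generated by $1$ and
$N$ self-adjoint elements of $\bigcup_KA_K$, then no unitary in
$1+\rad_\kappa(C)$ is homotopic to $w(u,v)$ in $U(A)$.
\end{lemma}

\begin{proof}
Let $\ell$ be the syllable length of $w$, and put
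\[k=2N\ell+1,\qquad h=2N\ell M_k,\qquad\kappa=\ell\rank V_k.\]
Then $\mu_j\geq kM_k\geq h+1$ for all $j\geq k$.

Let $b_1,\dots,b_N$ be the generators of $C$, and suppose that a unitary
$a\in1+\rad_\kappa(C)$ is homotopic to $w(u,v)$. Choose $K>k$ so large that
$C\subseteq A_K$ and that $a$ is homotopic to $w(u_K,v_K)$ in $U(A_K)$. By
(\ref{retr}), $\hat a$ is homotopic to $w(u_K,v_K)$ in $U(I(V_K))$. Write
\[V_K=V_k\oplus\widetilde W,\qquad
\widetilde W=\bigoplus_{k\leq j<K}L_j^{\oplus D_j},\]
and set
\[Y=\prod_{j<k}\CP^{D_j}\times\prod_{k\leq j<K}\CP^{(h+1)D_j},\qquad
V'=\widetilde W^{\oplus h}.\]
Let $f\colon\s^1\times Y\to X_K$ be given by linear inclusions of the
projective spaces and by fixing points in the higher spheres. In the bundle
$\bigl(\bigoplus_{j<K}L_j^{\oplus D_j}\bigr)\oplus V'$, the multiplicity of
each $L_j$ equals the complex dimension of the $j$-th factor of $Y$. Its top
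Chern number is therefore $1$, and $(Y,f,V')$ is a test for $(V_K,z)$. Let
$\Phi$ be its invariant. By Propositions \ref{hom} and \ref{free}, there is an
interval $J=(m,m+\ell]$ such that
\begin{equation}\label{nonzero}
\Phi(\hat a)_{m,m+\ell}\neq0.
\end{equation}

Form $\Omega_J$ over $\s^1\times Y$, and pull all bundles back along $f$. Each
$\omega\in\Omega_J$ gives two unital representations of $C$ on the fibre of
$(V_K)_J=(V_k)_J\oplus\widetilde W_J$, namely
\begin{equation}\label{tworeps}
b\mapsto b_J(f\omega)\qquad\text{and}\qquad
b\mapsto\Delta(q(b))_J(f\omega).
\end{equation}
Here $\Delta$ and $q$ are those of $A_K$. The bundle $(V_k)_J$ is spanned by
$\ell M_k$ continuous sections. Apply to each of these sections each of
$b_1,\dots,b_N$, in each of the two representations, and take the component in
$\widetilde W_J$. This produces $2N\ell M_k=h$ sections of $\widetilde W_J$,
that is, one section $\eta$ of $V'_J$.

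Suppose $\eta(\omega)=0$. Then the fibre of $(V_k)_J$ at $\omega$ is invariant
under the self-adjoint generators, and hence under $C$, in both
representations (\ref{tworeps}). This fibre has dimension $\kappa$, so
$\rad_\kappa(C)$ acts on it as zero in both. Consequently $a_J(f\omega)$ and
$\Delta(q(a))_J(f\omega)$ restrict to the identity on it, and so does
$\hat a_J(f\omega)$. In particular, $\hat a_J(f\omega)e_J=e_J$. Lemma
\ref{vanish} now contradicts (\ref{nonzero}).
\end{proof}

\begin{prop}\label{nosub}
No $C^\ast$-subalgebra $B\subseteq A$ of finite nuclear dimension with
$1\in B$ contains unitaries $u',v'$ which are homotopic in $U(A)$ to $u$ and
$v$ respectively.
\end{prop}

\begin{proof}
Suppose that $B$ is such a subalgebra, of nuclear dimension $d$. Since $F_2$
is not solvable, its derived subgroup of order $d^2+d+1$ contains an element
$w\neq1$. Put $N=3(d+1)$, and let $\kappa$ be given by Lemma \ref{few}.

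The algebra $B/\rad_\kappa(B)$ is separable and subhomogeneous (possibly
zero), of nuclear dimension at most $d$. By Lemma \ref{solv}, the image of
$w(u',v')$ in it is a product of exponentials. Hence there are self-adjoint
$b_1,\dots,b_p\in B$ and an element $y$ with
\begin{equation}\label{approx}
\norm{\exp(ib_1)\cdots\exp(ib_p)\,w(u',v')-1-y}<1,
\end{equation}
where $y$ is a finite sum of values on $B$ of the standard polynomial in
$2\kappa$ variables, multiplied on both sides by elements of $B$. Let
${\mathcal F}\subseteq B$ be the finite set consisting of $u'$, $v'$, the
$b_j$, and all the elements used to write down $y$.

We claim that ${\mathcal F}$ lies arbitrarily close to algebras $C$ of the
kind considered in Lemma \ref{few}. A finite-dimensional $C^\ast$-algebra $E$
is generated by two self-adjoint elements $x,x'$. So $C_0(0,1]\otimes E$ is
generated by the three self-adjoint elements $\mathrm{id}\otimes1$,
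$\mathrm{id}\otimes x$ and $\mathrm{id}\otimes x'$. By the definition of
nuclear dimension, for every $\epsilon>0$ there are thus $N$ self-adjoint
elements of $B$ such that each member of ${\mathcal F}$ is at distance less
than $\epsilon$ from a polynomial in them. This remains true when the $N$
elements are replaced by sufficiently close self-adjoint elements of
$\bigcup_KA_K$. The claim follows.

If $\epsilon$ is small enough, we can replace the members of ${\mathcal F}$ by
nearby elements of $C$ without violating (\ref{approx}). We can do so in such
a way that the $b_j$ remain self-adjoint and, by polar decomposition, that
$u'$ and $v'$ remain unitaries in the same components of $U(A)$. The new
element $y$ belongs to $\rad_\kappa(C)$. The unitary
$a'=\exp(ib_1)\cdots\exp(ib_p)\,w(u',v')\in C$ is homotopic to $w(u,v)$ in
$U(A)$, and its image in $C/\rad_\kappa(C)$ is at distance less than $1$ from
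the identity. Lifting the logarithm of this image, we find a self-adjoint
$b_0\in C$ with $\exp(ib_0)a'\in1+\rad_\kappa(C)$. This contradicts Lemma
\ref{few}.
\end{proof}

\begin{thm}\label{lfnd}
The algebra $A$ does not have locally finite nuclear dimension. In particular,
it is not approximately subhomogeneous.
\end{thm}

\begin{proof}
Suppose that a subalgebra $B$ of finite nuclear dimension contains elements at
distance less than $1$ from $u$ and from $v$. Adjoining the unit of $A$ keeps
the nuclear dimension finite. The two elements are invertible, and the unitary
parts of their polar decompositions lie in $B+\C1$ and are homotopic to $u$
and $v$. This is excluded by Proposition \ref{nosub}.

In an ASH algebra, every finite set lies arbitrarily close to a finitely
generated subhomogeneous subalgebra. By a theorem of Ng and Winter \cite{NW},
such a subalgebra has finite decomposition rank, and hence finite nuclear
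dimension. So $A$ is not ASH.
\end{proof}

\begin{remark}
The obstruction to amenability found here lives in the group of components.
Our arguments do not decide whether the identity component $U_0(A)$ is
amenable, either for the algebra above or for all nuclear algebras whose
non-zero quotients have tracial states. \tri
\end{remark}

\end{document}
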